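# A BEZOUT THEOREM AND O-MINIMALITY FOR SOLUTIONS OF LIPSCHITZ DIFFERENTIAL SYSTEMS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Khovanskii's Bezout theorem for Pfaffian functions to solutions of arbitrary polynomial differential systems in any number of variables (Noetherian functions), on a bounded box. The only new parameter is the product of the Lipschitz constant of the system and the size of the box. The bound is polynomial in the degrees, with the optimal exponent. We also prove that the finite-time trajectories of the Lipschitz vector fields definable in an o-minimal structure generate an o-minimal structure. Both results come from one inequality for the absolute rotation of a submanifold around a solution.

## 1. Introduction

This paper concerns the number of times a solution $f=(f_1,\dots,f_q)$ of a differential system

$$\frac{\partial f}{\partial x_j}=P_j(x,f(x)),\qquad j=1,\dots,n, \tag{$*$}$$

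can meet a tame set. What is known depends on whether the system is triangular.

Suppose first that the $P_j$ are polynomial maps of degree $\le\delta$ whose $i$-th components involve only $x,f_1,\dots,f_i$. The $f_i$ then form a Pfaffian chain. Khovanskii [Kh] proved that $n$ polynomial equations in $(x,f(x))$, of degrees $d_1,\dots,d_n$, have at most

$$2^{q(q-1)/2}\,d_1\cdots d_n\,E^{q},\qquad E=d_1+\dots+d_n+n\delta,$$

non-degenerate solutions. Wilkie [Wi] deduced that Pfaffian functions generate an o-minimal structure. Speissegger [Sp] extended this to triangular systems definable in any o-minimal structure.

Without triangularity the $f_i$ are called Noetherian, and the sine function shows that the domain must be restricted. Multiplicities of isolated solutions were bounded in [Ga-Kh], and deformations of non-isolated ones were studied in [Bi-No 1]. For $n=1$, Novikov and Yakovenko [No-Ya] obtained a bound in terms of the size of the system, with an iterated exponential dependence on the discrete data. Binyamini [Bi 2] gave an effective bound for all $n$, as Khovanskii had conjectured. That bound is not polynomial in the degrees. The polynomial bounds of [Bi 1] need algebraic coefficients, and involve heights and the distance to a locus of non-isolated intersections.

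Polynomial dependence on the degrees is what the proof of Wilkie's conjecture in [Bi-No-Za] uses, and extending it beyond the Pfaffian class is a main problem of [Bi-No 2]. For non-triangular systems that are only definable, we know of no general finiteness theorem. Particular cases at a singular point are treated in [Ro-Sa-Sc] and [LG-Ma-Sa].

Comte and Yomdin [Co-Yo] showed that the rotation of trajectories of a Lipschitz field, around a point or around each other, is controlled by the Lipschitz constant $K$ and the time $T$. Our aim is to show that control by $KT$ can replace triangularity altogether. On a box of side $T$, the Khovanskii bound holds for every polynomial system $(*)$ in the form

$$2^{9q^2}\,d_1\cdots d_n\,(E+nKT)^q .$$

Moreover, every o-minimal structure stays o-minimal when one adds the finite-time trajectories of its Lipschitz vector fields.

Several ideas below are borrowed. The plan of bounding intersections through the rotation around algebraic sets comes from Grigoriev and Yomdin [Gr-Yo], who carried it out in special cases. Our main inequality extends to all dimensions the Rolle inequality for curves of [Kh-Ya]. Its proof uses a weighted version of the form behind the monotonicity formula for varifolds [Al]. The elimination procedure is modelled on [Kh] and [Sp].

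Section 2 defines the absolute rotation of a submanifold of any dimension. In Section 3 we bound it by the rotation of hypersurfaces (Theorem 3.1). We then prove our two main results, the Bezout theorem (Theorem 3.3) and the o-minimality theorem (Theorem 3.6). We end with a polynomial bound for deformations of non-isolated intersections.

## 2. Absolute rotation in higher dimension

### 2.1. Rotation of a manifold and of its slices

Let $M$ be a $C^1$ manifold of dimension $m$ and let $w:M\to\mathbb R^q$ be a $C^1$ map. On $M^\circ=\{w\ne0\}$ put $u=w/|w|$. For an increasing multi-index $I=(i_1,\dots,i_k)$ write $du_I=du_{i_1}\wedge\dots\wedge du_{i_k}$. Consider the density

$$|du^m|=\Big(\sum_{|I|=m}|du_I|^2\Big)^{1/2}.$$

**Definition.** The *absolute rotation* of $M$ is $R(M)=\int_{M^\circ}|du^m|$. For $m=0$ it is the number of points of $M^\circ$.

Thus $R(M)$ is the volume of the spherical image of $M$, counted with multiplicity. For $m=1$ it is the absolute rotation of [Co-Yo].

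Let $m\ge1$. To a 1-form $\xi$ on $M^\circ$ we attach the density

$$\|\xi\|=\Big(\sum_{|J|=m-1}|\xi\wedge du_J|^2\Big)^{1/2}.$$

If $\xi$ takes values in a Euclidean space, we set $\|\xi\|^2=\sum_i\|\xi_i\|^2$. At each point this is a seminorm, independent of the orthonormal bases used. It does not increase when a linear map of norm $\le1$ is applied to the values of $\xi$. All integrals of such densities are taken over $M^\circ$.

**Lemma 2.1. —** *Let $\varphi$ be a $C^1$ function on $M$, and put $M_\tau=\{\varphi=\tau,\ d\varphi\ne0\}$. For every Borel function $g\ge0$,*

$$\int g(\varphi)\,\|d\varphi\|=\int_{\mathbb R}g(\tau)\,R(M_\tau)\,d\tau .$$

**Proof.** The integrand vanishes where $d\varphi=0$. Elsewhere, take $\varphi$ as a local coordinate and apply Fubini's theorem. □

### 2.2. Rotation around a solution

Let $\omega$ be a continuous $\mathbb R^q$-valued 1-form on $M$, equal to $dw$ at every zero of $w$. Let $\pi$ be the orthogonal projection onto $u^\perp$. We have $du=\pi\,dw/|w|$.

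**Definition.** The *drift* is the 1-form

$$\eta=du-\frac{\pi\,\omega}{|w|}=\frac{\pi(dw-\omega)}{|w|}.$$

The basic example is a submanifold $M$ of the space of pairs $(x,y)$, with

$$w=y-f(x),\qquad \omega=dy-\sum_jP_j(x,y)\,dx_j, \tag{1}$$

where $f$ solves $(*)$. Then $R(M)$ measures the rotation of $M$ around the graph of $f$. We have $dw-\omega=\sum_j\big(P_j(x,y)-P_j(x,f(x))\big)dx_j$. So if the $P_j$ are $K$-Lipschitz in $y$,

$$\|\eta\|\le K\sum_j\|dx_j\|. \tag{2}$$

Return to the general case. Let $M^+$ be the open set where $\omega$ is injective. Zeros of $w$ in $M^+$ are isolated. We call them *simple*, and write $Z(M)$ for their number.

If $M$ is oriented by a volume form $\mathrm{vol}$, write $\omega_I=b_I\,\mathrm{vol}$ for $|I|=m$. This defines $b:M\to\Lambda^m\mathbb R^q$, and $M^+=\{b\ne0\}$. On $M^+$, the unit $m$-vector $\beta=b/|b|$ represents the oriented plane $\omega(TM)$. In example (1), $\beta$ does not depend on the solution $f$.

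**Lemma 2.2. —** *At a point of $M^\circ$, let $a_1,\dots,a_m$ and $\eta_1,\dots,\eta_m$ be the components of $du$ and $\eta$ along $m$ orthonormal vectors. If $(a_1-\eta_1)\wedge\dots\wedge(a_m-\eta_m)$ is not a positive multiple of $a_1\wedge\dots\wedge a_m$, then*

$$|a_1\wedge\dots\wedge a_m|\le\|\eta\|.$$

*In particular, $|du^m|\le\|\eta\|$ on $M^\circ\setminus M^+$.*

**Proof.** We may assume that the $a_j$ are independent, and write $\eta_i=\sum_jA_{ij}a_j$. By hypothesis $\det(\mathrm{Id}-A)\le0$. So $A$ has a real eigenvalue $\ge1$, and $\sum A_{ij}^2\ge1$. Now

$$A_{ij}\,a_1\wedge\dots\wedge a_m=\pm\,\eta_i\wedge\bigwedge_{k\ne j}a_k ,$$

and the right-hand sides are distinct terms in the definition of $\|\eta\|$. This gives the inequality.

For the last assertion we may assume that $du$ is injective. Take an orthonormal basis of its image. The $a_i-\eta_i$ are components of $\pi\omega/|w|$, so their product vanishes outside $M^+$. □

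## 3. Intersections with solutions of Lipschitz systems

We show first that the rotation of $M$ and its number of simple zeros are controlled by integrals of the type computed in Lemma 2.1. The functions to which that lemma will be applied are coordinates, cut-off functions and components of $\beta$. None of them involves $f$. Their level sets are therefore as tame as $M$ and the system, and we can argue by induction on the dimension.

### 3.1. A Rolle inequality for the absolute rotation

**Theorem 3.1. —** *Let $M$ be an oriented $C^2$ manifold of dimension $m$, with $1\le m\le q$. Let $w,\omega$ be as in Section 2.2, and assume that $\beta$ is $C^1$. For every Lipschitz function $\chi:M^+\to[0,1]$ with compact support,*

$$\int\chi\,|du^m|+2|S^{m-1}|\sum_{w(z)=0}\chi(z)\ \le\ 2\int\|d\chi\|+2^{q+2}\int\chi\,\big(\|d\beta\|+\|\eta\|\big).$$

*Here $|S^{m-1}|$ is the volume of the unit sphere of $\mathbb R^m$, and $|S^0|=2$.*

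**Proof.** On $M^+\cap M^\circ$ let $\alpha=|u\wedge\beta|$. This is the sine of the angle between $u$ and the plane of $\beta$. For an orthonormal basis $(e_i)$ of $\mathbb R^q$, put

$$\Theta_0=\sum_{|J|=m-1}\langle\beta,u\wedge e_J\rangle\,du_J,\qquad \Theta=(2-\alpha)\,\Theta_0 .$$

These forms do not depend on the basis. The coefficients of $\Theta_0$ form a vector of norm $\le1$, so

$$|\xi\wedge\Theta|\le2\|\xi\| \tag{3}$$

for every 1-form $\xi$.

The form $\Theta$ can be written $\sum\varphi_J\,du_J$ with locally Lipschitz $\varphi_J$. For such a form we define the differential as $\sum d\varphi_J\wedge du_J$. If the $\varphi_J$ have compact support, the integral of the differential vanishes, as one sees by approximating $u$ in the $C^1$ topology. We identify $m$-forms with signed densities by means of the orientation.

**Lemma 3.2. —** *Almost everywhere on $M^+\cap M^\circ$,*

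$$|du^m|\le d\Theta+2^{q+2}\big(\|d\beta\|+\|\eta\|\big).$$

We first finish the proof of the theorem. The support of $\chi$ contains finitely many zeros of $w$. Near such a zero $z$, let $v$ be the orthogonal projection of $w$ onto the oriented plane of $\beta(z)$. Since $dw=\omega$ at $z$, the map $v$ is a positively oriented $C^1$ chart. In this chart $w=v+h(v)$, with $h(0)=0$ and $dh(0)=0$. As $v\to0$ we thus have

$$u=\frac v{|v|}+o(1),\qquad du=d\frac v{|v|}+o(|v|^{-1}),\qquad\alpha=o(1).$$

Hence $\Theta=2\vartheta+o(|v|^{1-m})$, where $\vartheta$ is the pull-back of the volume form of $S^{m-1}$ by $v/|v|$.

Let $\lambda_\varepsilon=\min(1,\max(0,|v|/\varepsilon-1))$ near each of these zeros, and $\lambda_\varepsilon=1$ elsewhere. Then

$$\int\chi\,d\lambda_\varepsilon\wedge\Theta\longrightarrow2|S^{m-1}|\sum_{w(z)=0}\chi(z)\qquad(\varepsilon\to0).$$

Since $\int d(\chi\lambda_\varepsilon\Theta)=0$, inequality (3) gives

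$$\int\chi\lambda_\varepsilon\,d\Theta+\int\chi\,d\lambda_\varepsilon\wedge\Theta\le2\int\|d\chi\| .$$

Insert Lemma 3.2 and let $\varepsilon$ decrease to $0$. The theorem follows by monotone convergence. □

**Proof of Lemma 3.2.** Differentiation gives

$$d\Theta_0=m\sum_{|I|=m}\beta_I\,du_I+\Xi,\qquad \Xi=\sum_J\langle d\beta,u\wedge e_J\rangle\wedge du_J .$$

The sum defining $\Xi$ has at most $2^q$ terms, so $|\Xi|\le2^q\|d\beta\|$.

*First case: $\alpha>0$.* Fix the point. Choose a constant orthonormal basis in which, at this point,

$$\beta=e_1\wedge\dots\wedge e_m,\qquad u=c\,e_1+\alpha\,e_{m+1},\qquad c^2+\alpha^2=1 .$$

Put $e'=-\alpha e_1+c\,e_{m+1}$, $a=\langle du,e'\rangle$ and $\Pi=du_2\wedge\dots\wedge du_m$, with $\Pi=1$ if $m=1$. Since $du\perp u$, we have $du_1=-\alpha a$ and $du_{m+1}=c\,a$. Therefore

$$\Theta_0=c\,\Pi,\qquad d\Theta_0=-m\alpha\,a\wedge\Pi+\Xi .$$

Differentiating $\alpha=|u\wedge\beta|$ gives

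$$d\alpha=c\,a+\xi,\qquad \xi=\langle e_{m+1}\wedge\beta,\ u\wedge d\beta\rangle,\qquad\|\xi\|\le\|d\beta\| .$$

Consequently

$$d\Theta=-g\,a\wedge\Pi-c\,\xi\wedge\Pi+(2-\alpha)\,\Xi,\qquad g=c^2+m\alpha(2-\alpha).$$

We have $g\ge1+2\alpha-2\alpha^2\ge1$ and $g\le m+1$. It follows that

$$-g\,a\wedge\Pi\le d\Theta+(1+2^{q+1})\|d\beta\|. \tag{4}$$

At our point, $\omega$ takes values in the span of $e_1,\dots,e_m$, and $\omega_1\wedge\dots\wedge\omega_m>0$. The vectors $e',e_2,\dots,e_m$ are orthonormal and orthogonal to $u$. With $\eta'=\langle\eta,e'\rangle$ we get

$$(a-\eta')\wedge(du_2-\eta_2)\wedge\dots\wedge(du_m-\eta_m)=-\alpha\,|w|^{-m}\,\omega_1\wedge\dots\wedge\omega_m<0 .$$

By Lemma 2.2, either $a\wedge\Pi\le0$ or $|a\wedge\Pi|\le\|\eta\|$. In both cases

$$|a\wedge\Pi|\le-g\,a\wedge\Pi+(m+2)\|\eta\|. \tag{5}$$

Finally, compute $du^m$ in the orthonormal basis $e',e_2,\dots,e_m,e_{m+2},\dots,e_q$ of $u^\perp$. Every component other than $a\wedge\Pi$ has a factor $du_i$ with $i\ge m+2$, and for these indices $du_i=\eta_i$. So

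$$|du^m|\le|a\wedge\Pi|+\|\eta\|. \tag{6}$$

Inequalities (4), (5) and (6) give the lemma in this case.

*Second case: $\alpha=0$.* Almost everywhere on this set, $d\alpha=0$ and $d(u\wedge\beta)=0$. At such a point choose the basis so that $\beta=e_1\wedge\dots\wedge e_m$ and $u=\pm e_1$. Then $du_1=0$, and so $d\Theta=2\Xi$.

From $du\wedge\beta=-u\wedge d\beta$ we obtain $\sum_{i>m}\|du_i\|^2\le\|d\beta\|^2$. Every non-zero component of $du^m$ has a factor $du_i$ with $i>m$. Hence

$$|du^m|\le\|d\beta\|\le d\Theta+(1+2^{q+1})\|d\beta\|.\qquad\square$$

**Remark.** The weight $2-\alpha$ is essential. With a constant weight, the coefficient $g$ would vanish at $\alpha=0$, and we would lose control of the parts of $M$ whose image under $w$ is nearly a cone.

### 3.2. Polynomial systems

A solution of $n$ equations in $n$ unknowns is *non-degenerate* if the Jacobian does not vanish there. Our first main result is the following.

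**Theorem 3.3. —** *Let $X\subset\mathbb R^n$ be a product of open intervals of length $\le T$, and let $Y\subset\mathbb R^q$ be a product of open intervals. Let $P_1,\dots,P_n:\mathbb R^{n+q}\to\mathbb R^q$ be polynomial maps of degree $\le\delta$ such that*

$$|P_j(x,y)-P_j(x,y')|\le K|y-y'|\qquad(x\in X;\ y,y'\in Y).$$

*Let $f:X\to Y$ be a $C^1$ solution of $(*)$. Let $Q_1,\dots,Q_n$ be real polynomials of degrees at most $d_1,\dots,d_n\ge1$. Put $E=d_1+\dots+d_n+n\delta$ and $r=\min(n,q)$. Then the system*

$$Q_1(x,f(x))=\dots=Q_n(x,f(x))=0$$

*has at most*

$$2^{9q^2}\,d_1\cdots d_n\,E^{q-r}\,(E+nKT)^r$$

*non-degenerate solutions in $X$.*

No assumption is made on the coefficients of the $Q_i$, and the system may have other solutions, isolated or not.

**Proof.** Put $N=n+q$ and $z=(x,y)$, and define $w,\omega$ by (1). For a tuple of polynomials $Q=(Q_1,\dots,Q_k)$, let

$$M(Q)=\{z\in X\times Y:\ Q(z)=0,\ dQ_1\wedge\dots\wedge dQ_k\ne0\}.$$

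This is an oriented manifold of dimension $m=N-k$. For $k=n$, the non-degenerate solutions are exactly the simple zeros of $w$ on $M(Q)$.

**Lemma 3.4. —** *Let $1\le m\le q$ and $k=N-m$. Let $e\ge1$ be at least $\deg Q_1+\dots+\deg Q_k+n\delta$. Put*

$$S=\sup_{\deg G\le e}R\big(M(Q,G)\big),\qquad S'=\sup_{j,\tau}R\big(M(Q,x_j-\tau)\big).$$

*Then*

$$R(M(Q))+2|S^{m-1}|\,Z(M(Q))\le2^{3q+4}\big(S+n(1+KT)S'\big).$$

Assume the lemma. We apply it $q$ times, starting from $(Q_1,\dots,Q_n)$. Each step adds one equation and at most doubles $e$. So at step $i=0,\dots,q-1$ we may take $e=2^iE$.

This produces $2^q$ terms. Each is the supremum of $R(M)$ over a class of systems of $N$ equations in $\mathbb R^N$, and is bounded by Bezout's theorem. Consider a term in which an equation $x_j=\tau$ was chosen $l$ times. It vanishes if $l>n$, because the differentials are then dependent. Otherwise $l\le r$, and its contribution is at most

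$$2^{q(3q+4)}\,2^{q(q-1)/2}\,d_1\cdots d_n\,E^{q-l}\,(n+nKT)^l .$$

Since $n\le E$, we have $E^{q-l}(n+nKT)^l\le E^{q-r}(E+nKT)^r$. The cube inscribed in the unit ball shows that $|S^{q-1}|\ge q^{-q/2}\ge2^{-q^2/2}$. The total power of $2$ is therefore at most

$$q+q(3q+4)+\tfrac12q(q-1)+\tfrac12q^2\le9q^2 .\qquad\square$$

**Proof of Lemma 3.4.** Write $M=M(Q)$. For $|I|=m$, define a polynomial $b_I$ by

$$dQ_1\wedge\dots\wedge dQ_k\wedge\omega_I=b_I\,dz_1\wedge\dots\wedge dz_N .$$

Each term of this determinant contains at most $n$ components of the $P_j$, so $\deg b_I\le e$. There are at most $2^q$ indices $I$. For a suitable volume form on $M$, the restriction of $b=(b_I)$ is the map $b$ of Section 2.2. Moreover, every point of $X\times Y$ with $Q=0$ and $b\ne0$ lies in $M^+$.

We apply Theorem 3.1 to

$$\chi=\psi_0\big(\max_I|b_I|\big)\prod_{l=1}^N\psi_l(z_l),$$

where all the $\psi$ are Lipschitz with values in $[0,1]$. The function $\psi_0$ is non-decreasing and vanishes near $0$. For $l\ge1$, the function $\psi_l$ has total variation $2$ and compact support in the $l$-th interval of $X\times Y$. The support of $\chi$ in $M$ is then a compact subset of $M^+$. We estimate the three terms on the right of Theorem 3.1 by Lemma 2.1.

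*The cut-off.* Almost everywhere,

$$\|d\chi\|\le\sum_I\psi_0'(|b_I|)\,\|db_I\|+\sum_l|\psi_l'(z_l)|\,\|dz_l\| .$$

The level sets of the $b_I$ and of the $y_i$ have rotation $\le S$. Those of the $x_j$ have rotation $\le S'$. Hence

$$\int\|d\chi\|\le(2^{q+1}+2q)S+2nS'\le2^{q+2}S+2nS' .$$

*The plane field.* On the part of $M^+$ where $|b_J|$ is the largest of the $|b_I|$, put $\rho_I=b_I/b_J\in[-1,1]$. There $\beta=\pm\rho/|\rho|$ with $|\rho|\ge1$, so $\|d\beta\|\le\sum_I\|d\rho_I\|$. The regular part of $\{\rho_I=\tau\}$ is contained in $M(Q,b_I-\tau b_J)$. Summing over $I$ and $J$ gives

$$\int_{M^+}\|d\beta\|\le2\cdot4^q\,S .$$

*The drift.* By (2), $\int_M\|\eta\|\le nKT\,S'$.

Now let $\chi$ increase to $1$ on $M^+$, and use Lemma 2.2 on $M\setminus M^+$. The left side in the lemma is then at most

$$2\,(2^{q+2}S+2nS')+2^{q+2}\,(2\cdot4^qS+nKT\,S'),$$

and this is at most $2^{3q+4}(S+n(1+KT)S')$. □

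**Remark.** When all $d_i$ equal $d$, the bound has order $d^{\,n+q}$. This exponent is attained whenever $x_1,\dots,x_n,f_1,\dots,f_q$ are algebraically independent. Indeed, the polynomials of degree $\le k$ in $(x,f)$ then form a space of functions of dimension $\nu=\binom{k+n+q}{k}$. Choose points $p_1,\dots,p_\nu\in X$ and a basis $(\ell_i)$ of this space with $\ell_i(p_{i'})=\delta_{ii'}$. The functions

$$Q_j=\sum_i\ell_i^2\,\big(x_j-x_j(p_i)\big)$$

have degree $\le2k+1$, and every $p_i$ is a non-degenerate common zero.

The exponent $n$ of $KT$ is attained for $q=2n$, by the functions $\cos Kx_j,\ \sin Kx_j$ and the equations $\sin Kx_j=0$.

**Corollary 3.5. —** *Let $f$ be as in Theorem 3.3. The common zero set in $X$ of any finite family of polynomials of degree $\le d$ in $(x,f(x))$, with $d\ge1$, has at most $C(n,q)\,(d+\delta+KT)^{n+q}$ connected components.*

**Proof.** We follow Milnor [Mi]. The function $f$ is smooth by $(*)$. Let $H$ be the sum of the squares of the equations. Write $X=\prod(a_j,a_j')$ and put $\varphi=\prod(x_j-a_j)(a_j'-x_j)$.

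Choose one point in each of finitely many components. Let $\varepsilon'>0$ be a regular value of $\varphi$, smaller than the values of $\varphi$ at these points. Put $G=H-\varepsilon(\varphi-\varepsilon')$. As $\varepsilon$ decreases to $0$, the compact sets $\{G\le0\}\subset X$ decrease to $\{H=0,\ \varphi\ge\varepsilon'\}$. So for small $\varepsilon$ the chosen points lie in distinct components of $\{G\le0\}$.

By Sard's theorem we can choose $\varepsilon$ so that $\{G=0\}$ is a regular hypersurface. We can then choose a linear form whose restriction to this hypersurface is a Morse function. Its minimum on each component of $\{G\le0\}$ is a non-degenerate solution of

$$G=\partial_{v_2}G=\dots=\partial_{v_n}G=0,$$

where $v_2,\dots,v_n$ span its kernel. These equations are polynomials of degree $\le2d+2n+\delta$ in $(x,f)$, so Theorem 3.3 applies. □

### 3.3. Definable systems

Let $\mathcal R$ be an o-minimal expansion of the real field. "Definable" means definable in $\mathcal R$ with parameters. We use cell decomposition and uniform finiteness as in [Dr], [Dr-Mi].

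**Definition.** A $C^1$ map $f:J\to Y$ is a *Lipschitz solution over* $\mathcal R$ if $J$ is an open interval, $Y\subset\mathbb R^q$ is definable, and $f'(t)=F(t,f(t))$ for a definable map $F:J\times Y\to\mathbb R^q$ such that

$$|F(t,y)-F(t,y')|\le K(t)\,|y-y'|,\qquad K\text{ continuous},\qquad\int_JK<\infty .$$

Every trajectory of a definable Lipschitz vector field, on a bounded time interval, is of this kind. Our second main result is the following.

**Theorem 3.6. —** *The expansion of $\mathcal R$ by all Lipschitz solutions over $\mathcal R$ is o-minimal.*

The proof rests on a uniform finiteness statement. Let $f_1,\dots,f_k$ be Lipschitz solutions, possibly repeated, with data $J_i,Y_i,F_i,K_i$. Put

$$U=\prod_i(J_i\times Y_i)\times\mathbb R^l,\qquad L=\prod_i\operatorname{graph}(f_i)\times\mathbb R^l .$$

**Proposition 3.7. —** *For every definable family $(A_s)$ of subsets of $U$, the number of connected components of $A_s\cap L$ is bounded. The bound is independent of $s$, and of the solutions $f_i$ of the given equations.*

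**Proof.** Set $w=(y_i-f_i(t_i))_i$ and $\omega=(dy_i-F_i\,dt_i)_i$, so that $L=\{w=0\}$. For every tangent vector $\zeta$,

$$|(dw-\omega)(\zeta)|\le|w|\sum_iK_i(t_i)\,|dt_i(\zeta)|,\qquad\text{and}\qquad\|\eta\|\le\sum_iK_i(t_i)\,\|dt_i\|. \tag{7}$$

Call a definable family $(M_s)$ *regular of dimension $m$* if the following hold:

- the $M_s$ are $C^2$ cells, identified with $\mathbb R^m$ by a definable family of $C^2$ diffeomorphisms;
- the restriction of $\omega$ to $M_s$ is $C^1$ and has constant rank.

By cell decomposition, a definable family of sets of dimension $\le m$ splits into finitely many regular families of dimension $m$ and a family of smaller dimension.

*Step 1.* We claim that $R$ is bounded on every definable family of $C^1$ manifolds of dimension $m$, and that $Z$ is bounded on every regular family of dimension $m$. For $m=0$ this is uniform finiteness.

Let $m\ge1$ and argue by induction. Sets of smaller dimension do not affect $R$, so it suffices to treat a regular family. By (7) and Lemma 2.1,

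$$\int_{M_s}\|\eta\|\le\sum_i\int_{J_i}K_i(\tau)\,R\big(M_s\cap\{t_i=\tau,\ dt_i\neq0\}\big)\,d\tau ,$$

where $dt_i$ is restricted to $M_s$. This is bounded by induction. If $\omega$ has rank $<m$, then $Z=0$ and Lemma 2.2 concludes.

Otherwise $M_s=M_s^+$. Let $\varphi$ be the squared norm on $M_s\simeq\mathbb R^m$. Apply Theorem 3.1 to $\chi=\psi(\varphi)$, where $\psi$ decreases from $1$ to $0$ and vanishes for large arguments. The regular level sets of $\varphi$ and of the functions $\beta_I\in[-1,1]$ form definable families of manifolds of dimension $m-1$. By Lemma 2.1 and induction, $\int\|d\chi\|$ and $\int\|d\beta\|$ are bounded independently of $s$, $\psi$ and the $f_i$. Letting $\chi$ increase to $1$ proves the claim.

*Step 2.* We prove the proposition by induction on $m=\max\dim A_s$. It suffices to treat a regular family $(M_s)$ of dimension $m$. If $\omega$ is injective on $M_s$, then $M_s\cap L$ consists of simple zeros, and Step 1 applies.

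Otherwise $D=\ker\omega$ is a $C^1$ subbundle of $TM_s$ of positive rank. By (7) and Gronwall's lemma, an integral curve of a local section of $D$ that starts in $L$ stays in $L$.

Identify $M_s$ with $\mathbb R^m$, and let $p\in\mathbb R^m$. Each component of $M_s\cap L$ is closed in $M_s$, so it has a point $z$ nearest to $p$. By the invariance just noted, $z$ belongs to the definable set

$$A_{s,p}=\{z:\ z-p\perp D_z\}.$$

Thus $M_s\cap L$ has no more components than $A_{s,p}\cap L$.

The set of pairs $(z,p)$ with $z\in A_{s,p}$ has dimension at most $2m-1$. So for each $s$ there is a $p$ with $\dim A_{s,p}<m$. The sets $A_{s,p}$ of dimension $<m$ form a definable family, and the induction hypothesis applies. □

**Proof of Theorem 3.6.** We use Wilkie's theorem of the complement [Wi], in the finitely smooth form due to Karpinski and Macintyre [Ka-Ma]:

*Let $\mathcal S=(\mathcal S_n)$ be collections of subsets of the spaces $\mathbb R^n$. Assume that $\mathcal S$ contains the semialgebraic sets and is stable under intersections, products, linear bijections and coordinate projections. Assume also that each $B\in\mathcal S_n$ satisfies:*

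*(i) the number of connected components of $B\cap V$ is bounded as $V$ ranges over the affine subspaces of $\mathbb R^n$;*

*(ii) there is $n'\ge n$ such that, for every $r$, the set $B$ is the projection of the zero set of a $C^r$ function on $\mathbb R^{n'}$ whose graph is in $\mathcal S$.*

*Then $\mathcal S$ is contained in an o-minimal structure.*

Let $\mathcal S_l$ consist of the projections to $\mathbb R^l$ of the sets $A\cap L$, with $A\subset U$ definable and $U,L$ as above. These are the sets obtained from definable relations and the relations $y=f(t)$ by conjunction and existential quantification. The stability assumptions are therefore satisfied. Condition (i) follows from Proposition 3.7, since the affine subspaces form a definable family.

For (ii), fix $r\ge1$ and consider one Lipschitz solution $f$. Decompose $J\times Y$ into $C^r$ cells on which $F$ is $C^r$. By Proposition 3.7, $J$ splits into finitely many points and open intervals, over each of which the graph of $f$ stays in one cell. On each interval the equation shows, by induction on the order of differentiability, that $f$ is $C^r$.

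For each piece, let $\theta_j:\mathbb R\to J$ be a smooth semialgebraic map onto it. Then

$$h(t,y,\sigma)=\prod_j\big(|t-\theta_j(\sigma)|^2+|y-f(\theta_j(\sigma))|^2\big)$$

is a $C^r$ function on $\mathbb R^{q+2}$. Its graph is in $\mathcal S$, and its zero set projects onto the graph of $f$.

Next, a definable set $A$ is the projection of a closed definable set. For every $r$, the latter is the zero set of a definable $C^r$ function $g$ [Dr-Mi, 4.22]. The sum of $g^2$ and of the functions $h$ attached to $f_1,\dots,f_k$ has the properties required in (ii), and its number of variables does not depend on $r$.

So $\mathcal S$ lies in an o-minimal structure. That structure contains $\mathcal R$ and all Lipschitz solutions over $\mathcal R$. □

**Corollary 3.8. —**

*(i) Every o-minimal expansion of the real field has an o-minimal expansion that defines all Lipschitz solutions over itself.*

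*(ii) Let $v$ be a definable Lipschitz vector field and $A$ a definable set. There is a constant $C$ such that, for every trajectory of $v$ on a time interval of length $T\ge1$, the set of times spent in $A$ has at most $CT$ connected components.*

**Proof.** For (i), iterate Theorem 3.6 countably many times and take the union. For (ii), apply Proposition 3.7 with $k=1$ and $J=(0,1)$, and cover the interior of the time interval by at most $2T$ translates of $J$. □

**Remark.** Neither hypothesis of Theorem 3.6 can be dropped. The solution $(\cos t,\sin t)$ on $\mathbb R$ shows that $K$ must be integrable. Example 3.3 of [Co-Yo], a smooth field with a trajectory that turns infinitely often around a line in finite time, shows that $F$ must be definable. The theorem concerns individual solutions; we make no claim about the flow as a function of the initial condition.

**Example of application: deformations of non-isolated intersections.**

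Gabrielov and Khovanskii [Ga-Kh] asked how many isolated solutions of a deformed Noetherian system can converge to one point, when the limit system has a non-isolated solution there. An effective bound follows from [Bi 2]. Theorem 3.3 gives a polynomial one.

Consider a holomorphic solution $f:X\to Y$ of $(*)$, with complex polynomial data. Here $X\subset\mathbb C^n$ and $Y\subset\mathbb C^q$ are boxes in the underlying real spaces. Define $T$, $K$ and $E$ as in Theorem 3.3.

**Theorem 3.9. —** *The system $Q_1(x,f(x))=\dots=Q_n(x,f(x))=0$ has at most*

$$2^{36q^2}\,(d_1\cdots d_n)^2\,(2E+2nKT)^{2q}$$

*isolated solutions in $X$, counted with multiplicity.*

**Proof.** Take finitely many isolated solutions and add small generic constants to the $Q_i$. A solution of multiplicity $\mu$ splits into $\mu$ non-degenerate ones. Separate real and imaginary parts, and apply Theorem 3.3 with $2n$ variables and $2q$ functions. □

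Near a given point we may shrink $X$ until $KT\le1$. So in any deformation that respects the degree bounds, at most $2^{36q^2}(d_1\cdots d_n)^2(4E)^{2q}$ isolated solutions converge to that point. We do not claim that the exponents in this complex bound are optimal.
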